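\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\p{\partial}
\def\bpa{\bar\partial}
\def\ddb{i\partial\bar\partial}
\def\tm{t_{\max}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Null}{Null}
\renewcommand{\Re}{\mathsf{Re}\,}

\begin{document}

\title{The existence time of the pluriclosed flow\\ on K\"ahler manifolds and on blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any pluriclosed metric on a compact K\"ahler manifold, we show that the pluriclosed flow stays smooth for as long as its Aeppli class stays positive. This proves the existence conjecture of Streets and Tian on K\"ahler manifolds of every dimension, with no assumption on curvature or symmetry. Moreover, finite time singularities form exactly along the null locus of the limit class, and for semiample canonical bundle the rescaled flow has the same limit as the K\"ahler-Ricci flow. The argument works relative to a holomorphic map. We use this to prove the conjecture also on a non-K\"ahler class, the blow-ups of nilmanifolds with nilpotent complex structure.
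\end{abstract}

\maketitle

\section*{Introduction}

A canonical Hermitian metric is expected to satisfy a curvature equation together with a closedness condition that attaches a cohomology class to it. The two main conditions are the \emph{balanced} one, $d\omega^{n-1}=0$, and the \emph{pluriclosed} one, $\p\bpa\omega=0$. On the balanced side, Fusi and Giusti \cite{FG} extended the Arezzo-Pacard construction \cite{AP} to blow-ups of Chern-Ricci flat manifolds. Their work points to a difficulty common to both conditions: a class is no longer parametrized by a single function, so that scalar techniques apply only after choosing an ansatz. The Fino-Vezzoni conjecture \cite{FV1} predicts that the two kinds of metric coexist only on K\"ahler manifolds. In \cite{FV2} it was strengthened to a conjecture on the \emph{pluriclosed flow} of Streets and Tian \cite{ST1},
\begin{equation}\label{pcf}
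\p_t\omega=-(\Ric^{B}(\omega))^{1,1},\qquad \omega|_{t=0}=\omega_0,
\end{equation}
where $\Ric^B$ is the Bismut-Ricci form. On a balanced manifold with $c_1=0$, every solution should exist for all times and converge to a K\"ahler metric.

The basic problem about \eqref{pcf} is how long its solutions exist. Let $M$ be a compact complex manifold, let $\omega_0$ be pluriclosed and let $[0,\tm)$ be the maximal interval on which the solution is smooth. Its Aeppli class is $[\omega_0]_A-2\pi t\,c_1(M)$, so $\tm$ is at most
\[
t_*:=\sup\{t\ge0\ |\ [\omega_0]_A-2\pi t\,c_1(M)\text{ contains a pluriclosed metric}\}.
\]
Streets and Tian conjectured in \cite{ST2} that $\tm=t_*$. When $\omega_0$ is K\"ahler, \eqref{pcf} is the K\"ahler-Ricci flow and this is the theorem of Tian and Zhang \cite{TZ}, following Cao \cite{Ca} and Tsuji \cite{Ts}. Their proof rests on the reduction to a scalar equation, which is lost as soon as $d\omega_0\neq0$, even on a projective manifold.

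The conjecture has been proved in the presence of special background geometry. This includes metrics of non-positive bisectional curvature \cite{S1}, Bismut-flat metrics and minimal non-K\"ahler surfaces of non-negative Kodaira dimension \cite{GJS}, and K\"ahler Calabi-Yau backgrounds in the study of generalized K\"ahler structures \cite{AFSU}. See also \cite{FV2} for invariant initial data.

Our main result settles the conjecture for all pluriclosed metrics on all K\"ahler manifolds. On such a manifold we identify Aeppli and de Rham classes of type $(1,1)$. For a nef class $a$, the \emph{null locus} $\Null(a)$ is the union of the irreducible subvarieties $V\subseteq M$ of positive dimension with $\int_Va^{\dim V}=0$.

\begin{thm}\label{main}
Let $M$ be a compact K\"ahler manifold and let $\omega_0$ be any pluriclosed metric on $M$. Then $\tm=t_*$.

If $t_*<\infty$, set $Z=\Null([\omega_0]_A-2\pi t_*c_1(M))$. As $t\to t_*$, the solution converges in $C^\infty_{loc}(M\setminus Z)$ to a pluriclosed metric, while no point of $Z$ has a neighbourhood on which $\omega_t$ stays above a fixed metric.
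\end{thm}

For K\"ahler $\omega_0$, the second assertion is due to Collins and Tosatti \cite{CT}, whose description of the null locus we use. By Theorem \ref{main}, the flow exists for all times exactly when $K_M$ is nef. When $K_M$ is semiample we also determine its limit.

\begin{thm}\label{long}
Let $M$ be a compact K\"ahler manifold and let $\omega_0$ be any pluriclosed metric on $M$.
\begin{enumerate}
\item[(i)] If $c_1(M)=0$, then $\omega_t$ converges smoothly to the Ricci-flat K\"ahler metric in $[\omega_0]_A$.
\item[(ii)] If $K_M$ is semiample of positive Kodaira dimension, then $\omega_t/t$ converges as a current to the canonical current $\omega_{can}$ of Song and Tian \cite{SoT}.
\item[(iii)] If $K_M$ is nef and big, the convergence in \emph{(ii)} is smooth away from $\Null(K_M)$. In particular, if $K_M$ is ample, $\omega_t/t$ converges smoothly on $M$ to the K\"ahler-Einstein metric.
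\end{enumerate}
\end{thm}

Part (i) overlaps with the work of Apostolov, Fu, Streets and Ustinovskiy \cite{AFSU}. We include a proof but do not claim it as new.

On a balanced manifold, these theorems reduce both the Streets-Tian conjecture and the flow conjecture of \cite{FV2} to the original Fino-Vezzoni conjecture. Both therefore hold, for arbitrary initial data, on balanced manifolds that lie in Fujiki's class \cite{Ch}, or are discrete quotients of a homogeneous space with compact isotropy \cite{Kw}, or carry a Hermitian connection with parallel torsion \cite{CZ}.

Our estimates also apply when the torsion of the class is pulled back by a holomorphic map (Corollary \ref{criterion}). This leads to blow-ups of non-K\"ahler Chern-Ricci flat manifolds, the pluriclosed counterpart of the setting of \cite{FG}.

\begin{thm}\label{nil}
Let $N$ be a compact nilmanifold with a nilpotent complex structure. Let $M$ be its blow-up along disjoint connected complex submanifolds of codimensions $r_1,\dots,r_k\ge2$, with exceptional divisors $E_1,\dots,E_k$. Given any pluriclosed metric $\omega_0$ on $M$, let $a_j$ be the area of a line in a fibre of $E_j$. Then
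\[
\tm=t_*=\min_j\frac{a_j}{2\pi(r_j-1)},
\]
and the flow degenerates exactly along the divisors which realize the minimum.
\end{thm}

We do not prove the conjecture on arbitrary non-K\"ahler manifolds.

Let us describe the proof. Following Streets \cite{S1}, we write the solution as a background form, plus $\ddb\varphi$, plus the $(1,1)$-part of the differential of a $1$-form. The Schwarz lemma bounds the metric by $e^{C\varphi}$, so the problem is to bound $\varphi$ from above. Here the K\"ahler argument breaks down, because $\varphi$ is not uniformly quasi-plurisubharmonic.

However, in a suitable gauge the $1$-form is bounded with respect to the \emph{evolving} metric. On a holomorphic disc, its contribution to Jensen's formula can then be absorbed by the area of the disc, up to a term which diverges only like an iterated logarithm. This gives an inequality of the form
\[
\sup\varphi\le C+C\log\log\sup|\omega|,
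\]
which closes the estimate. This inequality, similar in spirit to that of Brezis and Gallou\"et \cite{BG}, is the main new ingredient. The average of $\varphi$ is controlled separately, through Streets' generalized scalar curvature \cite{S2}.

Section \ref{setup} fixes the notation and introduces the potentials, and Section \ref{evol} collects the consequences of the maximum principle. In Section \ref{proof} we prove the estimate on discs and Theorem \ref{main}. Section \ref{infty} contains the proof of Theorem \ref{long}. Section \ref{examples} treats blow-ups and proves Theorem \ref{nil}.

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\section{General setup}\label{setup}

\subsection{Preliminaries and notations}
Throughout, $M$ is a compact connected complex manifold of dimension $n\geq2$, with a fixed Gauduchon metric $h$. For a volume form $\nu$ we write $\Ric(\nu)=-\ddb\log\nu$.

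Let $\omega=ig_{k\bar l}\,dz^k\wedge d\bar z^l$ be a Hermitian metric. We denote by $\nabla$ and $\bar\nabla$ the $(1,0)$ and $(0,1)$ parts of its Chern connection. Norms refer to $\omega$ unless otherwise stated. Formulas with repeated lower indices are written at a point where $g_{k\bar l}=\delta_{kl}$. We set
\[
T_{ik\bar j}=\p_ig_{k\bar j}-\p_kg_{i\bar j},\qquad \tau_k=g^{i\bar j}T_{ik\bar j},\qquad |T|^2=\tfrac12\sum|T_{ik\bar j}|^2,\qquad Q_{k\bar l}=T_{ik\bar j}\overline{T_{il\bar j}},
\]
and we let $S$ be the second Chern-Ricci tensor. The metric is pluriclosed if and only if $\p_{\bar l}T_{ik\bar j}$ is symmetric in $j$ and $l$.

We put $\Delta=g^{i\bar j}\nabla_i\nabla_{\bar j}$. For a $(1,0)$-form $\beta$ we define
\[
\dv\beta=g^{k\bar l}\p_{\bar l}\beta_k,\qquad d_A\beta=i(\p\bar\beta-\bpa\beta),\quad\text{so that}\quad (d_A\beta)_{k\bar l}=\p_{\bar l}\beta_k+\p_k\overline{\beta_l}.
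\]
Two real pluriclosed $(1,1)$-forms have the same Aeppli class when they differ by some $d_A\beta$. Note that $\tr_\omega d_A\beta=2\Re\dv\beta$, and that $d_A\p U=2\,\ddb\,\Re U$ for every complex function $U$.

The following identities are standard, see \cite{ST1,S1}. We check them in order to fix the normalizations.

\begin{lem}\label{ident}
If $\omega$ is pluriclosed, then
\[
\dv\tau=|T|^2,\qquad \p_p\tau_k-\p_k\tau_p=g^{i\bar j}\nabla_iT_{pk\bar j},\qquad (d_A\tau-\Ric(\omega^n))_{k\bar l}=-S_{k\bar l}+Q_{k\bar l}.
\]
Moreover, for every volume form $\nu$ and every $(1,0)$-form $\beta$,
\begin{equation}\label{parts}
\int_M\dv\beta\;\nu=\int_M\langle\beta,w_\nu\rangle\,\nu,\qquad w_\nu:=\tau+\p\log\frac{\omega^n}{\nu}.
\end{equation}
\end{lem}

\begin{proof}
We have $\tau_k=g^{i\bar j}\p_ig_{k\bar j}-\p_k\log\det g$. At the chosen point, $\Gamma_{ik}^j=\p_ig_{k\bar j}$.

First, $\dv\tau=\p_{\bar k}T_{ik\bar i}-\overline{\Gamma_{ki}^j}\,T_{ik\bar j}$. The first term vanishes by the pluriclosed condition, and the second equals $|T|^2$ by skew-symmetry.

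Both sides of the second identity are equal to $\p_iT_{pk\bar i}-\Gamma_{pj}^i\Gamma_{ik}^j+\Gamma_{kj}^i\Gamma_{ip}^j$.

By the pluriclosed condition, the left-hand side of the third identity is
\[
\p_i\p_{\bar i}g_{k\bar l}-\Gamma_{ik}^j\overline{\Gamma_{li}^j}-\Gamma_{ki}^j\overline{\Gamma_{il}^j}+\Gamma_{ki}^j\overline{\Gamma_{li}^j}
=\Big(\p_i\p_{\bar i}g_{k\bar l}-\Gamma_{ik}^j\overline{\Gamma_{il}^j}\Big)+Q_{k\bar l},
\]
and the bracket is $-S_{k\bar l}$.

Finally, identifying $\nu$ with its local density, $\p_i(\nu g^{i\bar l})=-\nu g^{k\bar l}(w_\nu)_k$. This gives \eqref{parts}.
\end{proof}

In this notation the flow \eqref{pcf} reads
\begin{equation}\label{flow}
\dot\omega=d_A\tau-\Ric(\omega^n),\qquad\text{that is,}\qquad \dot g=-S+Q.
\end{equation}
It has a unique short time solution \cite{ST1}. We will use the following interior estimate.

\begin{thm}[Streets \cite{S1}; see also \cite{JS,GJS}]\label{EK}
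Let $g$ solve \eqref{flow} on $B\times[t_0,t_1)$, where $B\subset\C^n$ is a ball. Let $\sigma$ be a family of $\p$-exact $(2,0)$-forms with $\p_{\bar j}\sigma_{ik}=T_{ik\bar j}$ and $\dot\sigma=\p\tau$. Assume that the entries of $g$, $g^{-1}$ and $\sigma$ are bounded by $K$. Then, for $B'\Subset B$ and $t_0<t_0'<t_1$, each derivative of $g$ is bounded on $B'\times[t_0',t_1)$ in terms of its order, $K$ and the two cylinders.
\end{thm}

This estimate is local. The Hermitian form $(X,\xi)\mapsto|X|^2+|\xi+\iota_X\sigma|^2$ on $\C^n\oplus(\C^n)^*$ has determinant one, and its values on constant vectors are subsolutions of the heat equation. The Evans-Krylov argument is applied to it in the ball.

\subsection{Setting up the potentials}\label{pot}
Let $\pi\colon M\to N$ be a holomorphic map to a compact Hermitian manifold $(N,h_N)$. Suppose that
\begin{equation}\label{class}
\omega_0=\theta+\pi^*\chi+d_A\alpha_0,
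\end{equation}
where $\theta$ is a closed real $(1,1)$-form on $M$ and $\chi$ is a pluriclosed real $(1,1)$-form on $N$. Neither is required to be positive. If $M$ is K\"ahler, the $\p\bpa$-Lemma allows us to take $N$ to be a point.

Fix a volume form $\mu$ of total mass one and write $\bar u=\int_Mu\,\mu$ for real functions $u$. Set
\[
\hat\omega_t=\theta+\pi^*\chi-t\Ric(\mu),\qquad f=\log\frac{\omega^n}{\mu},\qquad \Box=\p_t-\Delta.
\]
The tensor $\hat T_{ik\bar j}=\p_i\hat g_{k\bar j}-\p_k\hat g_{i\bar j}$ does not depend on $t$ and is pulled back from $N$.

Let $\alpha'=\alpha_0+\int_0^t\tau\,ds$, and let $U$ solve the linear equation $\Box U=\dv\alpha'$ with $U|_{t=0}=0$. We define
\[
\alpha=\alpha'+\p U,\qquad \varphi=\int_0^tf\,ds-2\Re U,\qquad \sigma=\p\alpha.
\]
Then $\dot U=\dv\alpha$. Integrating \eqref{flow} in time gives
\begin{equation}\label{dec}
\omega=\hat\omega_t+\ddb\varphi+d_A\alpha,\qquad T_{ik\bar j}=\hat T_{ik\bar j}+\p_{\bar j}\sigma_{ik}.
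\end{equation}
The potentials evolve by
\begin{equation}\label{dots}
\dot\alpha=\tau+\p\dv\alpha,\qquad\dot\sigma=\p\tau,\qquad \dot\varphi=f-2\Re\dv\alpha.
\end{equation}
Taking the trace in \eqref{dec}, we can rewrite the last equation as
\begin{equation}\label{boxphi}
\Box\varphi=\tr_\omega\hat\omega_t+f-n.
\end{equation}

On a coordinate ball, $\pi^*\chi=d_A\hat\alpha$ for a fixed form $\hat\alpha$. Hence Theorem \ref{EK} applies there with $\sigma+\p\hat\alpha$ in place of $\sigma$.

\section{Evolution equations}\label{evol}

Estimates of the kind collected here go back to \cite{S1,S2,AFSU}. We derive them directly in the form we need.

Let $\eta$ be a time-dependent $(p,0)$-form. In computing $\Box|\eta|^2$, the term containing $S$ which comes from $\dot g$ cancels the one which comes from commuting $\nabla_i$ and $\nabla_{\bar i}$. Therefore
\begin{equation}\label{bochner}
\Box|\eta|^2=-|\nabla\eta|^2-|\bar\nabla\eta|^2-Q(\eta)+2\Re\langle\dot\eta-\Delta\eta,\eta\rangle.
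\end{equation}
Here $Q(\eta)\ge0$, and $Q(\eta)=Q_{k\bar l}\overline{\eta_k}\eta_l$ when $p=1$.

The same computation applies to $\p\pi$, a holomorphic $1$-form with values in $\pi^*T^{1,0}N$, with an extra term coming from the curvature of $h_N$. It also applies to the identity map of $M$ with target metric $h$. Writing
\[
\Lambda_N=\tr_\omega\pi^*h_N,\qquad \Lambda=\tr_\omega h,
\]
we obtain the parabolic Schwarz inequalities
\begin{equation}\label{schwarz}
\Box\Lambda_N\le-|\nabla\p\pi|^2+C\Lambda_N^2,\qquad \Box\log\Lambda\le C\Lambda.
\end{equation}
We also record the elementary inequalities
\begin{equation}\label{elem}
f\ge-n\log\Lambda-C,\qquad \tr_h\omega\le Ce^f\Lambda^{n-1}.
\end{equation}

For a $(1,0)$-form $\beta$, define
\[
(\mathcal L\beta)_k=g^{i\bar j}\p_{\bar j}(\p_i\beta_k-\p_k\beta_i)+\p_k\dv\beta,\qquad P(\beta)_{j\bar i}=\p_{\bar i}\beta_j,\qquad R(\beta)_{j\bar i}=\overline{T_{ik\bar j}}\,\beta_k.
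\]

\begin{lem}\label{oneform}
For every time-dependent $(1,0)$-form $\beta$,
\[
\Box|\beta|^2=-|\nabla\beta|^2-|P(\beta)-R(\beta)|^2+2\Re\langle\dot\beta-\mathcal L\beta,\beta\rangle.
\]
\end{lem}

\begin{proof}
We have
\[
(\mathcal L\beta)_k=g^{i\bar j}\p_i\p_{\bar j}\beta_k+\p_kg^{i\bar j}\,\p_{\bar j}\beta_i=(\Delta\beta)_k+T_{ik\bar j}P(\beta)_{j\bar i}.
\]
Hence $\langle\mathcal L\beta-\Delta\beta,\beta\rangle=\langle P(\beta),R(\beta)\rangle$. Since $|\bar\nabla\beta|^2=|P(\beta)|^2$ and $Q(\beta)=|R(\beta)|^2$, the claim follows by completing the square in \eqref{bochner}.
\end{proof}

Let $\phi\ge0$ be the \emph{dilaton}, defined by $\Box\phi=|T|^2$ and $\phi|_{t=0}=0$. Set
\[
v=f-2\phi,\qquad\gamma=\tau+\p\phi,\qquad m=e^{-\phi}\omega^n.
\]
By Lemma \ref{ident} and \eqref{flow},
\begin{equation}\label{dil}
\dv\gamma=\dot\phi,\qquad \dot\omega=d_A\gamma+\ddb v-\Ric(\mu),\qquad \dot v=\tr_\omega(\ddb v-\Ric(\mu)).
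\end{equation}
The next lemma is the form taken in this gauge by the lower bound for the generalized scalar curvature \cite{S2}.

\begin{lem}\label{scal}
There is a constant $C$ such that $\dot v+|\gamma|^2\le C$ on $[0,\tm)$. Moreover, for every function $u\geq0$,
\[
\frac{d}{dt}\int_Mu\,m\le\int_M(\Box u+Cu)\,m.
\]
\end{lem}

\begin{proof}
Write $P=P(\gamma)$ and $R=R(\gamma)$. Differentiating the last identity in \eqref{dil} gives
\[
\Box\dot v=-\langle\dot\omega,\dot\omega-d_A\gamma\rangle=-|\dot g|^2+2\Re\langle\dot g,P\rangle.
\]
Next, $\dot T_{ik\bar j}=\p_{\bar j}(\p_i\gamma_k-\p_k\gamma_i)$, so $\dot\gamma_k=(\mathcal L\gamma)_k-\dot g_{j\bar i}T_{ik\bar j}$. By Lemma \ref{oneform},
\[
\Box|\gamma|^2=-|\nabla\gamma|^2-|P-R|^2-2\Re\langle\dot g,R\rangle.
\]
Adding the two equations, we get
\[
\Box(\dot v+|\gamma|^2)=-|\nabla\gamma|^2-|\dot g-P+R|^2\le0,
\]
and the first claim follows.

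For the second, note that $w_m=\gamma$. Applying \eqref{parts} to $\p u$ and to $u\gamma$ yields $\int\Delta u\,m=\int u(|\gamma|^2-\dot\phi)\,m$. Since $\dot m=(\dot v+\dot\phi)m$, we conclude that $\frac d{dt}\int u\,m=\int(\Box u+(\dot v+|\gamma|^2)u)\,m$.
\end{proof}

\begin{prop}\label{bounds}
Assume either that $N$ is a point, or that $\tm<\infty$ and $\Lambda_N$ is bounded. Then, on $[0,\tm)$,
\begin{equation}\label{asp}
|\alpha|+|\sigma|+\phi\le C.
\end{equation}
If $\tm<\infty$, then in addition $f\le C$ and $\int_M\varphi_+\,\omega^n\le C$.
\end{prop}

\begin{proof}
By \eqref{dec}, \eqref{dots} and Lemma \ref{ident},
\[
\dot\alpha_k=(\mathcal L\alpha)_k+g^{i\bar j}\hat T_{ik\bar j},\qquad \dot\sigma_{pk}=(\Delta\sigma)_{pk}+g^{i\bar j}\nabla_i\hat T_{pk\bar j}.
\]
If $N$ is a point, then $\hat T=0$. Lemma \ref{oneform} and \eqref{bochner} then give $\Box|\alpha|^2\le0$ and $\Box(|\sigma|^2+\phi)\le0$, whence \eqref{asp}.

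Suppose now that $\tm<\infty$ and $\Lambda_N\le C$. Since $\hat T$ is pulled back from $N$, we have $|\hat T|\le C$ and $|\nabla\hat T|\le C(1+|\nabla\p\pi|)$. Consequently
\begin{align*}
\Box|\alpha|^2&\le-|P(\alpha)-R(\alpha)|^2+C|\alpha|,\\
\Box|\sigma|^2&\le-\tfrac12|T|^2+|\nabla\p\pi|^2+C(1+|\sigma|^2).
\end{align*}
By \eqref{schwarz}, the function $u=1+\Lambda_N+|\alpha|^2+|\sigma|^2+\frac14\phi$ satisfies
\[
\Box u\le Cu-\tfrac14|T|^2-|P(\alpha)-R(\alpha)|^2.
\]
The maximum principle proves \eqref{asp}.

As $|R(\alpha)|\le C|T|$, we have $|\dv\alpha|\le C(|P(\alpha)-R(\alpha)|+|T|)$. Applying Lemma \ref{scal} to $u$ therefore gives
\[
\int_0^{\tm}\!\!\int_M|\dv\alpha|^2\,\omega^n\,dt\le C.
\]
Since $\dot v\le C$ and $\phi$ is bounded, $\omega_t^n\le C\omega_s^n$ whenever $s\le t$. In particular $f\le C$. Integrating the equation for $\varphi$ in \eqref{dots}, we conclude that
\[
\int_M(\varphi_t)_+\,\omega_t^n\le C+C\int_0^t\!\!\int_M|\dv\alpha_s|\,\omega_s^n\,ds\le C.\qedhere
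\]
\end{proof}

\section{Proof of the main Theorem}\label{proof}

\subsection{The estimate on holomorphic discs}
The next lemma concerns a single metric and does not involve the flow. Given a closed set $Z\subsetneq M$, we write $\delta=\min\{1,\mathrm{dist}_h(\cdot,Z)\}$, with $\delta\equiv1$ if $Z$ is empty.

\begin{lem}\label{disc}
Let $\omega=\hat\omega+\ddb\varphi+d_A\alpha$ be a Hermitian metric on $M$, where $\hat\omega,\varphi,\alpha$ are smooth and
\[
|\hat\omega|_h\le B,\qquad|\alpha|_\omega\le B.
\]
Then the following hold, with $C$ depending only on $M,h,\mu$ and $B$.
\begin{enumerate}
\item[(i)] $\|\varphi-\bar\varphi\|_{L^1(\mu)}\le C$.
\item[(ii)] If $0<r<e^{-2}$ and $\tr_h\omega\le r^{-2}$ on the $h$-ball of radius $r$ centred at $x$, then
\[
\varphi(x)\le\bar\varphi+C+C\log\log(1/r).
\]
\item[(iii)] If $\bar\varphi\le B$ and $\log\tr_h\omega\le B(1+\varphi_+-\log\delta)$, then $\varphi\le C-\log\delta$.
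\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $|\alpha|_h^2\le B^2\tr_h\omega$. Since $h$ is Gauduchon,
\[
\int_M\tr_h\omega\;h^n\le C+C\int_M|\alpha|_h\,h^n\le C+C\Big(\int_M\tr_h\omega\;h^n\Big)^{1/2}.
\]
Hence $\tr_h\omega$ is bounded in $L^1$ and $\alpha$ is bounded in $L^2$. So $\tr_h\ddb\varphi$ is the sum of a function bounded in $L^1$ and the divergence of a vector field bounded in $L^2$. Green's formula for the fixed operator $\tr_h\ddb$ gives (i).

(ii) Choose coordinates centred at $x$ on the unit ball, by translating a chart of a fixed finite atlas. We may assume that $h$ is smaller than the Euclidean metric in these charts. Restrict all the data to a complex line through the origin, with coordinate $\zeta$ and area element $dA$. We obtain
\[
\varphi_{\zeta\bar\zeta}=g-\hat g-2\Re a_{\bar\zeta},\qquad |a|^2\le B^2g,\qquad |\hat g|\le C,
\]
where $g$, $\hat g$ and $a$ are the coefficients of $\omega$, $\hat\omega$ and $\alpha$.

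Let $\eta$ be a radial cut-off, equal to $1$ for $|\zeta|\le\frac14$ and to $0$ for $|\zeta|\geq\frac12$. Set $G=\eta^2\log(1/|\zeta|)\ge0$. Then
\[
G_{\zeta\bar\zeta}=-\frac\pi2\delta_0+k,\qquad |G_{\bar\zeta}|^2\le\frac{C\,G}{|\zeta|^2\log(1/|\zeta|)}.
\]
Here $\delta_0$ is the Dirac mass, and $k$ is a smooth radial function supported in $\{\frac14\le|\zeta|\le\frac12\}$, with $\int k\,dA=\frac\pi2$. Integrating by parts,
\begin{equation}\label{jensen}
\frac\pi2(\varphi(x)-\bar\varphi)=\int k\,(\varphi-\bar\varphi)\,dA+\int G\hat g\,dA-\int\big(Gg+2\Re(aG_{\bar\zeta})\big)\,dA.
\end{equation}
On $\{r\le|\zeta|\le\frac12\}$ we use the positive term $Gg$ to absorb $a$:
\[
-Gg-2\Re(aG_{\bar\zeta})\le-Gg+2B\sqrt g\,|G_{\bar\zeta}|\le\frac{CB^2}{|\zeta|^2\log(1/|\zeta|)}.
\]
The integral of the right-hand side over this annulus is at most $C+C\log\log(1/r)$.

On $\{|\zeta|\le r\}$ we have $|aG_{\bar\zeta}|\le C/(r|\zeta|)$, whose integral is bounded. The term $\int G\hat g\,dA$ is bounded too.

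Finally, we average \eqref{jensen} over all lines through the origin. Because $k$ vanishes near $0$, the average of the first term on the right is at most $C\|\varphi-\bar\varphi\|_{L^1(\mu)}$. Together with (i), this proves (ii).

(iii) Let $x\notin Z$ be a maximum point of $\varphi+\log\delta$, and put $\lambda=\varphi(x)$. We may assume that the maximum is at least $1$. Then $\lambda\ge1$ and $\delta(x)\ge e^{1-\lambda}$.

On the ball of radius $e^{-\lambda}$ around $x$ we have $\delta\ge\delta(x)/2$. Therefore, on this ball,
\[
\varphi\le\lambda+1,\qquad-\log\delta\le\lambda,\qquad\log\tr_h\omega\le4B\lambda.
\]
We can thus apply (ii) with $r=e^{-(2B+3)\lambda}$, and obtain $\lambda\le C+C\log\lambda$. Hence $\lambda\le C$, and so $\varphi+\log\delta\le C$.
\end{proof}

\subsection{Estimates up to the singular time}
We return to the flow, in the setting of Subsection \ref{pot}. Let $Z\subsetneq M$ be an analytic set, possibly empty. By a \emph{barrier} along $Z$ we mean a smooth function $\rho\le0$ on $M\setminus Z$ which tends to $-\infty$ at $Z$ and satisfies $\rho\ge C\log\delta-C$.

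\begin{prop}\label{key}
Assume that $\tm<\infty$, that $\Lambda_N$ is bounded and that $\inf_t\int_M\omega_t^n>0$. Assume also that, for a barrier $\rho$ along $Z$ and constants $A,\varepsilon>0$,
\begin{equation}\label{barrier}
\hat\omega_{\tm}+\ddb\rho+A\pi^*h_N\ge3\varepsilon h\qquad\text{on }M\setminus Z.
\end{equation}
Then $\omega_t$ converges in $C^\infty_{loc}(M\setminus Z)$ to a pluriclosed metric as $t\to\tm$. In particular, $Z$ is not empty.
\end{prop}

\begin{proof}
We first bound $\bar\varphi$. By Proposition \ref{bounds} and Chebyshev's inequality, there is $C_0$ such that $\{\varphi\le C_0\}$ carries at least half of the volume of $\omega$. As $\omega^n\le C\mu$, the $\mu$-measure of this set is bounded away from zero. Lemma \ref{disc}(i) then gives $\bar\varphi\le C$.

Choose $t_0<\tm$ such that $\hat\omega_t\ge\hat\omega_{\tm}-\varepsilon h$ for $t\in[t_0,\tm]$. By \eqref{boxphi}, \eqref{barrier} and \eqref{elem}, on $(M\setminus Z)\times[t_0,\tm)$ we have
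\[
\Box(\varphi-\rho)\ge2\varepsilon\Lambda-A\Lambda_N+f-n\ge\varepsilon\Lambda-C.
\]
By \eqref{schwarz}, for $A'$ large the function $\log\Lambda-A'(\varphi-\rho)$ satisfies
\[
\Box\big(\log\Lambda-A'(\varphi-\rho)\big)\le C.
\]
It tends to $-\infty$ at $Z$, so the maximum principle bounds it from above. Using $f\le C$ and \eqref{elem}, we infer that
\[
\max\{\log\Lambda,\ \log\tr_h\omega\}\le C(1+\varphi_+-\log\delta).
\]

Lemma \ref{disc}(iii) now applies at each time, with uniform constants, and gives $\varphi\le C-\log\delta$. Therefore
\[
C^{-1}\delta^{C}h\le\omega_t\le C\delta^{-C}h.
\]
By \eqref{asp}, $\sigma$ is also locally bounded with respect to $h$ on $M\setminus Z$. Theorem \ref{EK} then bounds all space and time derivatives of $\omega$ locally on $M\setminus Z$, and the convergence follows.

If $Z$ were empty, we could restart the flow from the limit metric, contradicting the definition of $\tm$.
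\end{proof}

\subsection{Conclusion}
To control the volume we use the real $2$-form
\[
\Omega=\hat\omega_t+\ddb\varphi+d(i\bar\alpha-i\alpha)=\omega-i\sigma+i\bar\sigma.
\]
On a complex subspace of dimension $p$, the form $\Omega^p$ is the sum of $\omega^p$ and of positive multiples of the non-negative forms $\omega^{p-2j}\wedge\sigma^j\wedge\bar\sigma^j$. Hence $\Omega^p\ge\omega^p$ there. On the other hand, \eqref{asp} gives $|\Omega|\le C$.

\begin{proof}[Proof of Theorem \ref{main}]
Take $h$ K\"ahler and $N$ a point. Then $\Omega$ is closed and represents $[\omega_t]_A$. The previous observation, applied to $\Omega+sh$, shows that
\begin{equation}\label{numer}
\int_V([\omega_t]_A+s[h])^p\ge\int_V(\omega_t+sh)^p>0
\end{equation}
for every $s\ge0$ and every subvariety $V$ of dimension $p$. By the Demailly-P\u aun criterion \cite{DP}, $[\omega_t]_A$ is a K\"ahler class. Since $\omega_0$ is arbitrary, a class contains a pluriclosed metric if and only if it is K\"ahler.

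Suppose that $\tm<\infty$. The class $a=[\hat\omega_{\tm}]$ is nef; let $Z=\Null(a)$.

If $Z\neq M$, then $\int_Ma^n>0$. Since $\int_M\omega_t^n\ge C^{-1}\int_M\Omega_t^n$, the volume is bounded away from zero. By the theorem of Collins and Tosatti \cite{CT}, $Z$ is analytic and $a$ contains a K\"ahler current $\hat\omega_{\tm}+\ddb\rho$ with analytic singularities exactly along $Z$. By the \L ojasiewicz inequality, $\rho$ is a barrier after subtracting a constant. Proposition \ref{key} gives the convergence on $M\setminus Z$ and shows that $Z\ne\emptyset$.

Thus $Z\neq\emptyset$ in all cases. So $a$ is not K\"ahler, that is, $\tm=t_*$.

Finally, each point of $Z$ lies on a subvariety $V$ of dimension $p>0$ with $\int_Va^p=0$. By \eqref{numer}, $\int_V\omega_t^p\to0$. This excludes a lower bound for $\omega_t$ near that point.
\end{proof}

For a general map $\pi$, the same argument gives a continuation criterion on arbitrary compact complex manifolds.

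\begin{cor}\label{criterion}
Let $\omega_0$ be as in \eqref{class}. Assume that $\tm<\infty$ and that
\[
\theta-\tm\Ric(\mu)+A\pi^*h_N>0
\]
for some volume form $\mu$ and some $A>0$. Then $\tr_{\omega_t}\pi^*h_N$ is unbounded on $[0,\tm)$.
\end{cor}

\begin{proof}
Suppose that it is bounded. After increasing $A$, \eqref{barrier} holds with $Z=\emptyset$ and $\rho=0$.

Let $q$ be the generic rank of $\p\pi$. Forms of degree greater than $2q$ on $N$ pull back to zero, so Stokes' Theorem gives
\[
\int_M\Omega^{n-q}\wedge\pi^*h_N^q=\int_M(\hat\omega_t+A\pi^*h_N)^{n-q}\wedge\pi^*h_N^q.
\]
The left-hand side is at most $C\int_M\omega^n$, while the right-hand side has a positive limit as $t\to\tm$. So the volume is bounded away from zero, and Proposition \ref{key} gives a contradiction.
\end{proof}

\section{Long time behaviour}\label{infty}

In this section we prove Theorem \ref{long}. By Theorem \ref{main}, $\tm=\infty$. We take $N$ to be a point and $h=\theta$ to be a K\"ahler metric in $[\omega_0]_A$. Then \eqref{asp} holds uniformly in time.

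For a fixed volume form $\nu$ of mass one, set $F_\nu=\int_M\log(\omega^n/\nu)\,\nu$. Jensen's inequality and \eqref{numer} give
\begin{equation}\label{Fup}
F_\nu(t)\le\log V_t,\qquad V_t:=\int_M\hat\omega_t^n.
\end{equation}
By Lemma \ref{ident}, $\dot f=|T|^2+\dv w_\nu-\tr_\omega\Ric(\nu)$. Hence, using \eqref{parts} and \eqref{dots},
\begin{equation}\label{Fdot}
\dot F_\nu=\int_M\big(|T|^2+|w_\nu|^2-\tr_\omega\Ric(\nu)\big)\nu,\qquad
\frac d{dt}\int_M\varphi\,\nu=\int_M\big(f-2\Re\langle\alpha,w_\nu\rangle\big)\nu.
\end{equation}

\subsection{Vanishing first Chern class}
Choose $\mu$ with $\Ric(\mu)=0$. Then $\Box v=0$ by \eqref{dil}, so $|f|\le C$. From \eqref{Fdot} we get
\begin{equation}\label{energy}
\int_0^\infty\!\!\int_M(|T|^2+|w_\mu|^2)\,\mu\,dt<\infty,
\end{equation}
and then $|\bar\varphi(t)-\bar\varphi(s)|\le C$ for $|t-s|\le1$. Thus the function $u=\varphi-\int_t^{t+1}\bar\varphi\,ds$ satisfies
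\[
\|u\|_{L^1(\mu)}\le C,\qquad\Box u\ge\Lambda-C.
\]

We bound $u$ from below with the parabolic version of B\l ocki's argument \cite{Bl}. Let $(x,t_1)$ be a minimum point of $u$ over a bounded time interval. We may assume $t_1\ge1$. In coordinates $z$ centred at $x$, consider
\[
y=u(x,t_1)-u+\varepsilon\big(1-|z|^2-(t_1-t)\big)\qquad\text{on }\{|z|<1\}\times(t_1-1,t_1].
\]
For a small fixed $\varepsilon$ we have $\Box y\le C$. Moreover $y\le0$ on the parabolic boundary, and $y(x,t_1)=\varepsilon$.

The parabolic Alexandrov-Bakelman-Pucci estimate \cite{Tso} depends on the coefficients only through a lower bound for their determinant, which $f\le C$ provides. It gives
\[
\varepsilon\le C\,|\{y>0\}|^{1/(2n+1)}.
\]
On $\{y>0\}$ we have $u\le u(x,t_1)+\varepsilon$. The $L^1$ bound therefore yields $u\ge-C$.

For $A$ large, $\Box(\log\Lambda-Au)\le C-\Lambda$. The maximum principle and the lower bound on $u$ give $\log\Lambda\le Au+C$. By \eqref{elem} and Lemma \ref{disc}(iii), we get $u\le C$.

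So $\omega_t$ is uniformly equivalent to $\theta$, and Theorem \ref{EK} bounds all its derivatives. By \eqref{energy}, both $T$ and $\p f=w_\mu-\tau$ tend to zero. Every subsequential limit is thus a Ricci-flat K\"ahler metric in $[\theta]$. Such a metric is unique, which proves Theorem \ref{long}(i).

\subsection{Semiample canonical bundle}
Let $\kappa>0$ be the Kodaira dimension. Choose $\mu$ so that $\varpi=-\Ric(\mu)\ge0$ is a multiple of the pull-back of the Fubini-Study metric by the pluricanonical map. Then $\hat\omega_t=\theta+t\varpi$, and $V_t/t^\kappa$ has a limit $V_\infty>0$.

Let $\omega_\psi=\hat\omega_t+\ddb\psi$ be the K\"ahler-Ricci flow starting at $\theta$, with $\dot\psi=\log(\omega_\psi^n/\mu)$ and $\psi|_{t=0}=0$. Put
\[
\tilde\varphi=\frac1{1+t}\Big(\varphi-\kappa\int_0^t\log(1+s)\,ds\Big),
\]
and define $\tilde\psi$ from $\psi$ in the same way.

We use the following known facts \cite{TZ,SoT,To}. The functions $\tilde\psi$ converge in $L^1$ to a bounded $\varpi$-plurisubharmonic function $\psi_\infty$. It satisfies $\int_Me^{\psi_\infty}\mu=V_\infty$, and $\omega_{can}=\varpi+\ddb\psi_\infty$. When $\kappa=n$, $\omega_{can}$ is the singular K\"ahler-Einstein metric.

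By \eqref{boxphi},
\[
\Box(\varphi-\psi)=\tr_\omega\omega_\psi-n-\log\frac{\omega_\psi^n}{\omega^n}\ge0,
\]
so $\tilde\varphi\ge\tilde\psi$.

For the opposite inequality on average, take smooth functions $p_j$ decreasing to $\psi_\infty$ with $\varpi+\ddb p_j\ge-\theta/j$, see \cite{BK}. Let $\nu_j$ be $e^{p_j}\mu$, normalized to have mass one. Then $\Ric(\nu_j)\le\theta/j$. By \eqref{Fup} and \eqref{Fdot}, for each fixed $t$,
\[
\limsup_{j\to\infty}\int_0^t\!\!\int_M|w_{\nu_j}|^2\,\nu_j\,ds\le C\log(2+t).
\]
We integrate the second identity in \eqref{Fdot}, use \eqref{asp} and \eqref{Fup}, and let $j\to\infty$. With $\nu=V_\infty^{-1}e^{\psi_\infty}\mu$, this gives
\[
\int_M\varphi_t\,\nu\le t\int_M\psi_\infty\,\nu+\int_0^t\log\frac{V_s}{V_\infty}\,ds+C\sqrt{t\log(2+t)}.
\]
Hence $\limsup_{t\to\infty}\int\tilde\varphi\,\nu\le\int\psi_\infty\,\nu$. Together with $\tilde\varphi\geq\tilde\psi$, this shows that $\tilde\varphi\to\psi_\infty$ in $L^1$.

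Finally, $\int|\alpha|_\theta^2\,\mu\le C\int\tr_\theta\omega\,\mu\le C(1+t)$, so $\alpha/(1+t)\to0$ in $L^2$. Dividing \eqref{dec} by $1+t$ proves Theorem \ref{long}(ii).

\subsection{Minimal models of general type}
If $K_M$ is nef and big, it is semiample by the base point free theorem, and $\kappa=n$. By \cite{CT}, there is a barrier $\rho$ along $Z=\Null(K_M)$ with $\varpi+\ddb\rho\ge\varepsilon\theta$. Set
\[
\tilde\omega=\frac{\omega}{1+t},\qquad\tilde\Lambda=(1+t)\Lambda,\qquad\tilde v=v-n\log(1+t).
\]
By \eqref{dil}, $\Box v=\tr_\omega\varpi$. So, for $A$ large,
\[
(1+t)\,\Box\big(\log\tilde\Lambda-A(\tilde v-\rho)\big)\le C-\tilde\Lambda.
\]
At a maximum attained at a positive time we have $\tilde\Lambda\le C$, and then $\tilde v\ge-C$ by \eqref{elem} and \eqref{asp}. Hence $\log\tilde\Lambda\le A(\tilde v-\rho)+C$ everywhere.

Moreover,
\[
\Box(tv-\varphi)=n-2\phi-\Lambda\le n,
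\]
which gives $t\tilde v\le(1+t)\tilde\varphi+nt$. For $t\ge1$ we conclude that
\[
\max\{\log\tilde\Lambda,\ \log\tr_\theta\tilde\omega\}\le C(1+\tilde\varphi_+-\log\delta).
\]

The average of $\tilde\varphi$ is bounded by the previous subsection. So Lemma \ref{disc}(iii) applies to $\tilde\omega$, and bounds it from above and below on compact subsets of $M\setminus Z$.

For each $t$, the family $s\mapsto\omega_{t+(1+t)s}/(1+t)$ again solves \eqref{flow}, and $|\sigma|$ is unchanged by this rescaling. Theorem \ref{EK} then gives uniform local bounds on all derivatives of $\tilde\omega$. Since the limit was identified in (ii), Theorem \ref{long}(iii) follows.

\section{Examples}\label{examples}

\subsection{Blow-ups of K\"ahler Calabi-Yau manifolds}
Let $(Y,\omega_Y)$ be a compact Ricci-flat K\"ahler manifold, and let $b\colon M\to Y$ be its blow-up at finitely many points. Consider the classes
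\[
b^*[\omega_Y]-\varepsilon^2\sum_ja_j[E_j],\qquad a_j>0,\quad0<\varepsilon\ll1,
\]
which are those of the gluing construction in \cite{AP}.

Since $c_1(M)=-(n-1)\sum_j[E_j]$, along the flow the coefficient $\varepsilon^2a_j$ becomes $\varepsilon^2a_j-2\pi(n-1)t$. By Theorem \ref{main}, the flow starting at any pluriclosed metric in such a class exists until
\[
t_*=\frac{\varepsilon^2\min_ja_j}{2\pi(n-1)}.
\]
It converges smoothly outside the exceptional divisors of least weight.

\subsection{Blow-ups of nilmanifolds}
Let $N$ be a compact nilmanifold with a nilpotent complex structure. This means that there is an invariant $(1,0)$-coframe $\xi^1,\dots,\xi^n$ with
\[
d\xi^j\in\Lambda^2\langle\xi^1,\dots,\xi^{j-1},\bar\xi^1,\dots,\bar\xi^{j-1}\rangle.
\]
The form $\xi^1\wedge\dots\wedge\xi^n$ is closed, so $h_N=i\sum_j\xi^j\wedge\bar\xi^j$ is Chern-Ricci flat.

For instance, the structure equations
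\[
d\xi^1=d\xi^2=0,\qquad d\xi^3=\xi^1\wedge\xi^2+\xi^1\wedge\bar\xi^1+\tfrac12\xi^2\wedge\bar\xi^2
\]
define a non-K\"ahler nilmanifold on which $h_N$ is pluriclosed. By \cite{FT}, its blow-ups carry pluriclosed metrics as well.

\begin{lem}\label{nilschwarz}
Let $\pi\colon M\to N$ be any holomorphic map. Along every solution of \eqref{flow} on $M$ with $\tm<\infty$, the function $\Lambda_N$ is bounded.
\end{lem}

\begin{proof}
We write $\xi^j$ also for the pull-backs, and set
\[
D_j=\sum_{a\le j}\big(|\nabla\xi^a|^2+|\bar\nabla\xi^a|^2\big),\qquad u_0=0,\qquad u_j=|\xi^j|^2+2u_{j-1}.
\]
We show by induction that $u_j$ is bounded and that $\Box u_j\le C-D_j$.

The form $\bpa\xi^j$ is a combination with constant coefficients of the forms $\xi^a\wedge\bar\xi^b$ with $a,b<j$. The bound on $u_{j-1}$ thus gives $|\Delta\xi^j|\le C\sqrt{D_{j-1}}$. By \eqref{bochner},
\[
\Box u_j\le C-D_j-D_{j-1}+C|\xi^j|\sqrt{D_{j-1}}\le C(1+u_j)-D_j.
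\]
The maximum principle completes the induction, and $\Lambda_N\le u_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
Let $\pi\colon M\to N$ be the blow-down map. Choose Hermitian metrics on the bundles $\mathcal O(E_j)$ whose first Chern forms $\Theta_j$ have disjoint supports and are negative along the fibres of $E_j$. By the standard construction of metrics on blow-ups, we can arrange that, for any positive numbers $b_j$, the form $A\pi^*h_N-\sum_jb_j\Theta_j$ is positive for $A$ large.

Since $K_M=\sum_j(r_j-1)E_j$, we can choose $\mu$ with $\Ric(\mu)=-2\pi\sum_j(r_j-1)\Theta_j$.

By the blow-up formula \cite{Ste}, $H^{1,1}_A(M)$ is spanned by $\pi^*H_A^{1,1}(N)$ and the classes $[E_j]$. Thus \eqref{class} holds with $\theta=-\sum_ja_j\Theta_j$, and
\[
\hat\omega_t=\pi^*\chi-\sum_jb_j(t)\Theta_j,\qquad b_j(t)=a_j-2\pi(r_j-1)t.
\]
The number $b_j(t)$ is the pairing of $[\hat\omega_t]_A$ with a line in a fibre of $E_j$. Hence
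\[
\tm\le t_*\le\min_j\frac{a_j}{2\pi(r_j-1)}.
\]

Let $Z$ be the union of the divisors $E_j$ with $b_j(\tm)=0$. Let $s_j$ be a defining section of $E_j$ with $|s_j|\le1$, and set
\[
\rho=\frac1{2\pi}\sum_{E_j\subseteq Z}\log|s_j|^2.
\]
This is a barrier along $Z$. On $M\setminus Z$ we have $\ddb\rho=-\sum_{E_j\subseteq Z}\Theta_j$, so \eqref{barrier} holds.

By Lemma \ref{nilschwarz}, $\omega_t\ge C^{-1}\pi^*h_N$, which also bounds the volume away from zero. Proposition \ref{key} now shows that $\omega_t$ converges smoothly on $M\setminus Z$ and that $Z\neq\emptyset$. So both inequalities above are equalities.

Finally, every point of $Z$ lies on a line whose area tends to zero. Hence the metric degenerates at each point of $Z$.
\end{proof}

\end{document}
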